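# Node-private graphon estimation: polynomial time for any number of blocks, and the true price of privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a pure node-differentially-private estimator for stochastic block models and graphons whose worst-case running time is a fixed polynomial in the number of vertices $n$, for every number of blocks $k$. At every density, its error matches that of the $n^{\mathrm{poly}(k)}$-time algorithm of Chen et al. up to logarithmic factors. We also show that the privacy term $k^2\log n/(n\varepsilon)$ in the known bounds is not necessary, answering a question of Borgs, Chayes, Smith and Zadik. This yields the private minimax rate for Hölder graphons up to logarithmic factors.

## 1. Introduction

### Setting

Two graphs on $[n]$ are *neighbors* if they differ only in edges at one vertex. An algorithm is *$\varepsilon$-node-private* if, for all neighbors, the probability of every output event changes by a factor of at most $e^\varepsilon$.

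Throughout, $k\ge2$ divides $n$, $1\le d\le n$ and $0<\varepsilon\le1$. We write $\|\cdot\|$, $\|\cdot\|_{op}$ and $\|\cdot\|_*$ for the Frobenius, operator and nuclear norms, and $\|\cdot\|_2$ for $L^2$ norms. The symbol $\lesssim$ hides absolute constants, and $\tilde O$ hides a fixed power of $\log n$.

Let $\mathcal K$ be the set of symmetric $n\times n$ matrices with entries in $[0,1/n]$. For an unknown $M\in\mathcal K$, the observed graph $G$ contains each edge $ij$ independently with probability $dM_{ij}$. Its adjacency matrix is $A$. The scale $d$ is public; see the end of Section 6 for unknown density.

For a symmetric $B\in[0,1]^{k\times k}$ and an equipartition $z:[n]\to[k]$, put $M_{B,z}(i,j)=B(z(i),z(j))/n$. Fix any $B_0,z_0,a$ with
$$\|M-M_0\|\le a,\qquad M_0:=M_{B_0,z_0}.$$
The case $a=0$ is the balanced stochastic block model.

We identify $B_0$ with its step function on $[0,1]^2$. Error is measured in $\delta_2$, the $L^2$ distance minimized over measure-preserving relabelings of both arguments.

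In the *graphon model*, $M_{ij}=W(\xi_i,\xi_j)/n$, where $W:[0,1]^2\to[0,1]$ is symmetric and the $\xi_i$ are independent and uniform. Take $B_0$ to be the best $L^2$ approximation of $W$ on $k$ equal intervals, with error $\mathrm{app}_k(W)$. Label each vertex by its interval. Relabeling $O(\sqrt{nk})$ vertices in expectation gives an equipartition, so
$$\mathbb E a^2\lesssim \mathrm{app}_k(W)^2+\sqrt{k/n}.$$

### Previous results

Borgs, Chayes and Smith [BCS] gave the first node-private estimator. It takes exponential time. Borgs, Chayes, Smith and Zadik [BCSZ] improved its analysis. For $d\gtrsim\log n$, and apart from the cost of estimating the density, their bound on $\mathbb E\delta_2^2$ has order
$$a^2+\frac{\log k}{d}+\frac{k^2\log n}{n\varepsilon}.\tag{1}$$
They left open whether the last term is necessary.

Chen, Ding, d'Orsi, Hua, Liu and Steurer [C+] achieved
$$a^2+\frac{k}{d}+\frac{k^2\log n}{n\varepsilon}\qquad\text{in time }n^{\mathrm{poly}(k)}.\tag{2}$$
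They also proved that nontrivial estimation requires $n\varepsilon\gtrsim k^2$. There is low-degree evidence that efficient algorithms cannot substantially improve the term $k/d$ [LG].

To my knowledge, (1) and (2) are still the best bounds. Later node-private work concerns the edge density [CDHS] or the recovery of vertex labels [KZ, MDFL, MKLZ].

### New results

**Theorem 1.** There is an $\varepsilon$-node-private algorithm with worst-case running time $n^{O(1)}$, the exponent being an absolute constant, that outputs a $k$-step graphon $\hat W$ with
$$\mathbb E\,\delta_2^2(\hat W,B_0)\lesssim \log^2k\,\Big(a^2+\frac kd\Big)+\tilde O\Big(\frac{k^2}{n\varepsilon}\Big).$$
The algorithm does not need to know $a$.

Thus the optimal sample size $k^2/\varepsilon$ is attained in polynomial time, up to logarithms. The theorem covers bounded degrees. It also allows $k=n^{\Omega(1)}$, which is the choice needed for polynomial rates on smooth graphons.

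**Theorem 2.** Let $\ell\ge1$ be an integer and suppose $n\varepsilon\ge C\ell k^{2+1/\ell}\log n$. Given $a$, there is an $\varepsilon$-node-private estimator $\hat B\in[0,1]^{k\times k}$ with
$$\mathbb E\,\delta_2^2(\hat B,B_0)\lesssim \ell^2\Big(a^2+\frac{\log k}{d}\Big).$$

This error does not depend on $\varepsilon$, so the price of privacy is a threshold:

- For $n\varepsilon\ll k^2$, estimation is impossible [C+].
- For $n\varepsilon\gg k^2\log k\log n$, the non-private part of (1) is attained within a factor $O(\log^2k)$.
- For $n\varepsilon\gg k^{2.01}\log n$, it is attained within a constant factor.

**Theorem 3.** Let $0<\alpha\le1$ and $\varepsilon\ge1/n$. Over graphons with $|W(p)-W(p')|\le\|p-p'\|_1^\alpha$, the $\varepsilon$-node-private minimax risk in $\delta_2^2$ is
$$\tilde\Theta\big(d^{-1}+(n\varepsilon)^{-\alpha}\big).$$

By comparison, optimizing (1) over $k$ gives the privacy term $(n\varepsilon)^{-\alpha/(1+\alpha)}$.

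Theorem 1 loses logarithmic factors against (2), and its output steps may have unequal lengths. The estimators of Theorems 2 and 3 take exponential time.

### The idea behind Theorem 1

Convex scores give efficient exponential mechanisms [BST, HKM]. A block matrix, however, is identifiable only up to permutation, so its natural score has $k!$ symmetric optima. Choosing one of them from the data is unstable.

We describe the graph by a point cloud in $\tilde O(k)$ dimensions, written in a secret random frame. The main step (Section 3) constructs a strongly convex function minimized at this cloud. For neighboring graphs, the frames can be coupled so that the two functions differ by $\tilde O(1/n)$ *everywhere*. The construction passes the frame through a chain of $O(\log n)$ copies of a convex program. We then cluster the cloud using only log-concave sampling.

## 2. Potentials

A *potential* is a continuous function $V$ on a closed convex set such that $V-\|\cdot\|^2$ is convex and $\min V=0$. Its minimizer $X^*$ is its *center*. Two potentials on the same domain are *$\Delta$-close* if $\sup|V-V'|\le\Delta$. Strong convexity gives
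$$V(X)\ge\|X-X^*\|^2.\tag{3}$$
Hence the centers of $\Delta$-close potentials are within distance $\sqrt\Delta$.

We repeatedly use the fact that minimizing a jointly convex function over some of its variables preserves convexity.

**Lemma 4.** Every graph $G$ has a potential $V_G$ on $\mathcal K$ such that neighbors have $(160/n)$-close potentials. In the random model, its center $X^*$ satisfies $\mathbb E\|X^*-M_0\|^2\lesssim a^2+k/d$.

*Proof.* Adapting the flow extension of [KNRS], define
$$\mathrm{fl}_G(X)=\max\Big\{\sum_{i,j}F_{ij}:\ F=F^\top,\ 0\le F_{ij}\le \frac{A_{ij}X_{ij}}d,\ \sum_jF_{ij}\le\frac{20}n\ \ \forall i\Big\}.$$
This function is concave in $X$. Zeroing one row and column of $F$ shows that it changes by at most $40/n$ between neighbors. With $\lambda=C/\sqrt d$, let $V_G$ be
$$\|X\|^2-2\,\mathrm{fl}_G(X)+2\lambda\|X\|_*$$
minus its minimum over $\mathcal K$. This proves the first claim.

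Let $S$ be the set of vertices of degree above $20d$. A Chernoff bound gives $\mathbb E\sum_{i\in S}\deg i\le nde^{-17d}$. So with probability $1-O(1/d)$ this sum is at most $n$, and then $|S|\le n/(20d)$.

Let $\bar A$ be $A$ with the edges touching $S$ removed. We use [LLV, Theorem 1.1]: with probability $1-1/n$, any deletion of edges at up to $10n/d$ vertices that leaves all degrees $O(d)$ gives a matrix within $O(\sqrt d)$ of $\mathbb EA$ in operator norm. Thus $E=\bar A/d-M$ has $\|E\|_{op}\le\lambda$. The flow $F_{ij}=\bar A_{ij}X_{ij}/d$ is feasible, so
$$0\le \mathrm{fl}_G(X)-\langle M+E,X\rangle\le2/d\qquad(X\in\mathcal K).$$

Put $H=X^*-M_0$. Comparing the objective at $X^*$ and at $M_0$ gives
$$\|H\|^2\le2a\|H\|+2\lambda\big(\|H\|_*+\|M_0\|_*-\|X^*\|_*\big)+4/d.$$
Let $H_2$ be the compression of $H$ to $\ker M_0$, and let $H_1=H-H_2$. Then $H_1$ has rank at most $2k$, and $\|X^*\|_*\ge\|M_0\|_*+\|H_2\|_*-\|H_1\|_*$. So the parenthesis is at most $2\|H_1\|_*\le2\sqrt{2k}\,\|H\|$, and $\|H\|^2\lesssim a^2+k/d$. On the exceptional events we use $\|H\|\le1$. ∎

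**Lemma 5.** Let $V$ be a potential on a compact set, with center $Z^*$, and let $\mathcal C$ be compact and convex. Then
$$V^{\mathcal C}(P)=\min_Z\big\{4V(Z)+2\|P-Z\|^2-2\,\mathrm{dist}(Z,\mathcal C)^2\big\}$$
is a potential on $\mathcal C$, centered at the projection of $Z^*$ onto $\mathcal C$. The construction takes $\Delta$-close potentials to $4\Delta$-close potentials.

*Proof.* The objective is nonnegative. It vanishes when $Z=Z^*$ and $P$ is its projection. After subtracting $\|P\|^2$ it equals
$$4\big(V(Z)-\|Z\|^2\big)+\|P-2Z\|^2+2\max_{Q\in\mathcal C}\big(2\langle Q,Z\rangle-\|Q\|^2\big),$$
which is jointly convex. The closeness claim is immediate. ∎

## 3. Choosing coordinates stably

Let $q=30k$ and
$$\mathcal C=\{X\in\mathbb R^{n\times n}:\ 0\preceq X\preceq15I,\ \operatorname{tr}X\le q\}.$$
Write $\Pi_t(X)$ for the spectral projector of $X$ onto $[t,\infty)$.

A *frame* of $X\in\mathcal C$ is a matrix $h\in\mathbb R^{n\times q}$ with $hh^\top=\Pi_1(X)$. Frames exist by the trace bound, and they form a single orbit under right multiplication by $O(q)$.

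Fix a smooth function $\psi:\mathbb R\to[0,1]$ supported in $[3,15]$.

**Proposition 6.** To each potential $V$ on $\mathcal C$, with center $X^*$, and each frame $h$ of $X^*$, one can associate a potential $\Phi_{V,h}$ on $\mathbb R^{n\times q}$ with center $\psi(X^*)h$, such that the following holds.

If $V,V'$ are $\Delta$-close and $\Delta\ge1/n$, then uniformly random frames $h,h'$ of their centers can be coupled so that $\Phi_{V,h}$ and $\Phi_{V',h'}$ are always $O(\Delta\log^4n)$-close.

*Proof.* Choose $L=O(\log n)$ with $2^{1-L}L\operatorname{diam}(\mathcal C)^2\le1/n$.

**Step 1: a transport operator.** Let $S$ have density proportional to $(\sin(s/4)/s)^4$. Then $\mathbb ES^2=12$, and the characteristic function $\chi$ of $S$ is a real cubic spline supported in $[-1,1]$.

For $X,Y$ with eigenpairs $(\lambda_i,u_i)$ and $(\mu_j,v_j)$, define the real matrix
$$T(X,Y)=\mathbb E\big[e^{\mathrm iLSX}e^{-\mathrm iLSY}\big]=\sum_{i,j}\chi\big(L(\lambda_i-\mu_j)\big)\,u_iu_i^\top v_jv_j^\top.$$
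(Such filtering is inspired by quasi-adiabatic continuation [HW].) Clearly $\|T\|_{op}\le1$, $T(X,X)=I$ and $T(X,Y)^\top=T(Y,X)$. The support of $\chi$ gives
$$\Pi_t(X)\,T(X,Y)=\Pi_t(X)\,T(X,Y)\,\Pi_{t-1/L}(Y).\tag{4}$$

The key property is
$$\|T(X,Y)T(Y,Z)-T(X,Z)\|_*\le12L^2\|X-Y\|\,\|Y-Z\|.\tag{5}$$
To prove it, put $U=e^{\mathrm iLSX}e^{-\mathrm iLSY}$ and $U'=e^{\mathrm iLSY}e^{-\mathrm iLSZ}$, with the same $S$. Then $T(X,Z)=\mathbb E[UU']$. Up to sign, the matrix in (5) is therefore $\mathbb E[(U-\mathbb EU)(U'-\mathbb EU')]$. We have
$$\mathbb E\|U-\mathbb EU\|^2\le\mathbb E\|U-I\|^2\le12L^2\|X-Y\|^2,$$
and likewise for $U'$. Now apply $\|PQ\|_*\le\|P\|\|Q\|$ and Cauchy–Schwarz.

**Step 2: the definition.** For a chain $\vec X=(X_1,\dots,X_L)\in\mathcal C^L$, set
$$f(\vec X)=\psi(X_1)\,T(X_1,X_2)\cdots T(X_{L-1},X_L)\,T(X_L,X^*)\,h.$$
Then $\|f(\vec X)\|_{op}\le1$. Let $D(x,f)=\|x\|^2-\|f\|^2+2\|x-f\|_*$. For contractions $f,f'$ and every $x$, duality of the operator and nuclear norms gives
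$$D(x,f)\ge\|x-f\|^2,\qquad|D(x,f)-D(x,f')|\le4\|f-f'\|_*.\tag{6}$$
With $\kappa=CL^3$ for a large constant $C$, define
$$\Phi_{V,h}(x)=\min_{\vec X\in\mathcal C^L}\Big\{\kappa\sum_{j=1}^LV(X_j)+D\big(x,f(\vec X)\big)\Big\}.\tag{7}$$
This is nonnegative. The constant chain $X_j=X^*$ shows that it vanishes at $\psi(X^*)h$.

**Step 3: convexity.** By Duhamel's formula, the first derivative of $t\mapsto e^{\mathrm is(X+tH)}$ has Frobenius norm at most $|s|\|H\|$. The second derivative has nuclear norm at most $s^2\|H\|^2$.

Fourier inversion of $\psi$ gives
$$f(\vec X)=\int\hat\psi(s)\,\mathbb E\big[e^{\mathrm is_1X_1}\cdots e^{\mathrm is_LX_L}e^{-\mathrm iLS_LX^*}\big]h\,ds,$$
where the $S_j$ are independent copies of $S$, $s_1=s+LS_1$, and $s_j=L(S_j-S_{j-1})$ for $j>1$.

Differentiate in a direction $\vec H$. The product of unitaries has first derivative at most $\sum_j|s_j|\|H_j\|$ in Frobenius norm. Its second derivative is at most the square of this in nuclear norm. Since $\int|\hat\psi(s)|\,\mathbb E\sum_js_j^2\,ds\lesssim L^3$, we get
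$$\|\dot f\|^2+\|\ddot f\|_*\lesssim L^3\|\vec H\|^2.$$
So whenever $\|\Gamma\|_{op}\le2$, the second derivative of $\|f\|^2+\langle\Gamma,f\rangle$ is $O(L^3\|\vec H\|^2)$.

The objective in (7), minus $\|x\|^2$, equals
$$\max_{\|\Gamma\|_{op}\le2}\Big\{\kappa\sum_jV(X_j)-\|f\|^2-\langle\Gamma,f\rangle+\langle\Gamma,x\rangle\Big\}.$$
By the choice of $\kappa$, each function in this maximum is jointly convex in $(x,\vec X)$. Thus (7) is a convex program and $\Phi_{V,h}$ is a potential.

**Step 4: optimal chains end near the center.** Fix any $x$ and an optimal chain. Put $e_j=\|X_j-X^*\|$ and $E_j=\sum_{i\ge j}e_i^2$.

For $j<L$, replace $X_{j+1},\dots,X_L$ by $X^*$. By (3), the first term in (7) drops by at least $\kappa E_{j+1}$. Collapsing the product from the right with (5) shows that $f$ changes in nuclear norm by at most
$$12L^2\sum_{i=j}^{L-1}(e_i+e_{i+1})e_{i+1}\le24L^2E_j.$$
Optimality and (6) give $\kappa E_{j+1}\le96L^2E_j$, so $E_{j+1}\le E_j/2$. By the choice of $L$,
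$$\|X_L-X^*\|^2\le1/n\le\Delta.\tag{8}$$

**Step 5: changing the center.** Let $X'\in\mathcal C$ and $\delta=\|X'-X^*\|$. We construct a frame $h'$ of $X'$ such that the map $f'$ built from $(X',h')$ satisfies, for every chain,
$$\|f(\vec X)-f'(\vec X)\|_*\le12L^2\,\delta\,\big(\delta+\|X_L-X'\|\big).\tag{9}$$

Put $\Pi'=\Pi_2(X')$ and $N=\Pi'T(X',X^*)h$. By (4) and $hh^\top=\Pi_1(X^*)$,
$$NN^\top=\Pi'\,T(X',X^*)T(X^*,X')\,\Pi'.$$
So (5) gives $\|NN^\top-\Pi'\|_*\le12L^2\delta^2$.

Write $N=\sum_i\sigma_iu_iv_i^\top$, where the $u_i$ are an orthonormal basis of the range of $\Pi'$, the $v_i\in\mathbb R^q$ are orthonormal, and $0\le\sigma_i\le1$. Extend the $u_i$ to an orthonormal basis of the range of $\Pi_1(X')$, and extend the $v_i$ to an orthonormal family of the same size. Then $h'=\sum_iu_iv_i^\top$ is a frame of $X'$, and
$$\|\Pi'h'-N\|_*=\sum(1-\sigma_i)\le\sum(1-\sigma_i^2)\le12L^2\delta^2.$$

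Let $\Xi=\psi(X_1)T(X_1,X_2)\cdots T(X_{L-1},X_L)$. Since $\psi$ vanishes below $3$, applying (4) $L$ times gives $\Xi\,T(X_L,X')=\Xi\,T(X_L,X')\Pi'$. Hence $f'(\vec X)$ is within $12L^2\delta^2$, in nuclear norm, of
$$\Xi\,T(X_L,X')N=\Xi\,T(X_L,X')T(X',X^*)h.$$
One more application of (5) proves (9).

**Step 6: the coupling.** Take $X'$ to be the center of $V'$, so that $\delta\le\sqrt\Delta$. By (8), a chain that is optimal for either program has $\|X_L-X'\|\le2\sqrt\Delta$. Insert it into the other program. By (6) and (9),
$$|\Phi_{V,h}(x)-\Phi_{V',h'}(x)|\le\kappa L\Delta+144L^2\Delta\qquad\text{for all }x.$$
Finally, $\Phi_{V,hO}(x)=\Phi_{V,h}(xO^\top)$ for $O\in O(q)$. So $(hO,h'O)$, with $O$ Haar distributed, is the required coupling. ∎

## 4. From the graph to a point cloud

Let $U$ be a uniformly random vertex. The *cloud* of $x\in\mathbb R^{n\times r}$ is the random vector $\sqrt n\,x_U$, where $x_U$ is row $U$. Its law is $\mu_x$. The Wasserstein distance satisfies $W_2(\mu_x,\mu_{x'})\le\|x-x'\|$.

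A finitely supported measure $\mu$ on $\mathbb R^{r/2}\times\mathbb R^{r/2}$ defines a kernel as follows. Realize $\mu$ as the law of a function $(y_+,y_-)$ on $[0,1]$. View $y_\pm$ as operators from $\mathbb R^{r/2}$ to $L^2[0,1]$, and let $\mathcal W(\mu)$ be the kernel of
$$(y_+y_+^\top)^{1/2}-(y_-y_-^\top)^{1/2}.$$
Its value at $(s,t)$ is $\sum_\pm\pm\, y_\pm(s)^\top\Sigma_\pm^{-1/2}y_\pm(t)$, where $\Sigma_\pm$ are the second-moment matrices and inverses are pseudoinverses. So $\mathcal W(\mu)$ has one step for each atom of $\mu$.

The Araki–Yamagami inequality [AY] states that $y\mapsto(yy^\top)^{1/2}$ is $\sqrt2$-Lipschitz in Hilbert–Schmidt norm. Realizing an optimal coupling on $[0,1]$ gives
$$\delta_2\big(\mathcal W(\mu),\mathcal W(\nu)\big)\le2W_2(\mu,\nu).\tag{10}$$

**Proposition 7.** For some $r=\Theta(k\log n)$, every graph $G$ has a random potential $\Phi$ on $\mathbb R^{n\times r}$ with the following properties.

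(a) For neighbors, the potentials can be coupled to be always $O(\log^5n/n)$-close.

(b) Let $x^*$ be the center of $\Phi$, and let $\omega=\|X^*-M_0\|\le1$, with $X^*$ from Lemma 4. There is a matrix $x^0$ whose rows are constant on the blocks of $z_0$, such that
$$\|x^0\|\le1,\qquad\|x^*-x^0\|\lesssim\omega,\qquad\delta_2\big(\mathcal W(\mu_{x^0}),B_0\big)\lesssim\omega+\sqrt k/n.$$

*Proof.* Fix a standard smooth function $\phi\ge0$ supported in $[4,16]$ with $\sum_{j\in\mathbb Z}\phi(2^jt)^2=1$ for $t>0$. Use $\psi(t)=(t+1)\phi(t+1)/16$ in Section 3.

A *band* $\beta$ consists of a sign $\pm$ and a scale $\tau\in\{1,\frac12,\dots,2^{-\lceil\log_2n\rceil}\}$. The function
$$Z\mapsto\tau^{-2}V_G\big(\pm\tau(Z+I)\big)$$
is a potential with center $\pm X^*/\tau-I$. Apply Lemma 5 to it, and then Proposition 6 with an independent uniform frame $h_\beta$. Call the result $\Phi_\beta$.

Concatenate the coordinates of the bands, positive bands first, and put
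$$\Phi(x)=\sum_\beta(16\tau)^2\,\Phi_\beta\big(x_\beta/(16\tau)\big).$$
This is a potential. Under the coupling, each band changes by $O(\log^4n/n)$, which proves (a).

For (b), call a band *good* if $\tau\ge\omega/\sqrt k$. Since $M_0$ has rank at most $k$, the squared eigenvalues of $X^*$ beyond the $k$ largest sum to at most $\omega^2$. So in a good band, at most $2k$ eigenvalues exceed $\tau$ in absolute value.

Clipping the spectrum of $\pm X^*/\tau-I$ to $[0,15]$ then gives trace at most $q$. The clipped matrix is therefore the projection onto $\mathcal C$, and in good bands
$$x^*_\beta=\pm X^*\phi(\pm X^*/\tau)\,h_\beta.$$

In every band, $\|x_\beta^*\|^2\le(16\tau)^2q$. Let $\tilde x$ be $x^*$ with the bands that are not good set to zero. Summing a geometric series gives $\|x^*-\tilde x\|\lesssim\omega$.

We have $\tilde x=X^*\Gamma$ for a matrix $\Gamma$ with
$$\Gamma\Gamma^\top=\sum_{\text{good }\beta}\phi(\pm X^*/\tau)^2\preceq I.$$
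Set $x^0=M_0\Gamma$. Its rows are constant on blocks, $\|x^0\|\le1$, and $\|x^0-\tilde x\|\le\omega$.

Let $\tau_0\le2\omega/\sqrt k+1/n$ be the smallest good scale. The matrix $(\tilde x_+\tilde x_+^\top)^{1/2}-(\tilde x_-\tilde x_-^\top)^{1/2}$ is obtained from $X^*$ by shrinking eigenvalues toward zero, and those of absolute value at least $16\tau_0$ are unchanged. Its squared distance to $X^*$ is thus at most $k(16\tau_0)^2+\omega^2$. Multiplied by $n$, this matrix is the step function $\mathcal W(\mu_{\tilde x})$. Now apply (10) and the triangle inequality. ∎

## 5. Private clustering from a potential

**Proposition 8.** Let $r$ be as above, let $\Delta\ge1/n$, and put $\eta=\sqrt{kr\Delta/\varepsilon}$. There is a mechanism that maps a potential $\Phi$ on $\mathbb R^{n\times r}$ to a measure $\hat\mu$ with at most $k$ atoms, such that:

(a) For $\Delta$-close potentials, output probabilities differ by a factor of at most $e^\varepsilon$.

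(b) Let $x^*$ be the center of $\Phi$, and let $x^0$ have constant rows on $k$ equal blocks. If $\|x^*\|,\|x^0\|\le n$, then with probability $1-1/n$,
$$W_2(\hat\mu,\mu_{x^0})\lesssim\sigma\log k+\tilde O(\eta),\qquad\sigma:=\|x^*-x^0\|.$$

*Proof.* We cluster in $O(\log k)$ dimensions and then raise the dimension gradually. In dimension $m$ the sensitivity is larger by a factor $r/m$, but we release only $\tilde O(km)$ numbers. The two effects cancel.

**Projections.** Draw a Haar matrix $O\in O(r)$. Let $x^{[m]}$ be $\sqrt{r/m}$ times the first $m$ columns of $xO$. Let $Y_m^*$ and $Y_m^0$ be the clouds of $x^{*[m]}$ and $x^{0[m]}$. Both lie in $[-n^3,n^3]^m$. Put $\sigma_m=\|Y_m^*-Y_m^0\|_2$, so that $\mathbb E_O\,\sigma_m^2=\sigma^2$.

Let $m_0=\lceil C\log k\rceil$ and $g=\lceil\log_2n\rceil$. We use the dimensions $m_0,gm_0,g^2m_0,\dots$, with the last one capped at $r$. There are $O(\log k)$ of them. By Markov's inequality and the Johnson–Lindenstrauss lemma, the following hold with probability $0.9$:

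- $\sigma_{m_0}\lesssim\sigma$ and $\sum_m\sigma_m\lesssim\sigma\log k$.
- In each dimension $m$ used, the distances between the $k$ block values of $x^0$ are preserved within a factor $1\pm\zeta_m$, where $\zeta_m=\frac13\sqrt{m_0/m}$.

**A convex cost.** A *labeled cloud* is a triple $(U,J,Y)$. Here $J$ is a label from a finite set, jointly distributed with $U$, and $Y\in[-3n^3,3n^3]^m$ is a function of $(U,J)$. Let $\bar y$ have rows $n^{-1/2}\,\mathbb E[Y\mid U=i]$, and define
$$\mathrm{cost}=\frac rm\min\{\Phi(x):x^{[m]}=\bar y\}-\|\bar y\|^2+\mathbb E\|Y\|^2.$$

Use the variables $p_{ij}=\Pr[U=i,J=j]$ and $u_{ij}=\mathbb E[Y\mathbf 1_{U=i,J=j}]$. The first two terms together are convex, because $\Phi-\|\cdot\|^2$ is convex. The last term is $\sum\|u_{ij}\|^2/p_{ij}$, which is also convex.

The cost vanishes when $Y=Y_m^*$. By (3) and the bias–variance decomposition,
$$\mathrm{cost}\ge\|Y-Y_m^*\|_2^2.\tag{11}$$
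For $\Delta$-close potentials, the costs differ by at most $\Delta r/m$.

**Releases and privacy.** We access $\Phi$ only through $N_0=\tilde O(1)$ *releases*. Each release has a score $s(\theta)$ on a simplex or cube of dimension $N=\tilde O(km)$. The score is the minimum of the cost plus a public convex term, over labeled clouds satisfying constraints that are jointly linear in $(\theta,p_{ij},u_{ij})$. So $s$ is convex. A minimizing labeled cloud is a *witness* for $\theta$.

The release samples $\theta$ with density proportional to $e^{-\lambda s(\theta)}$, where $\lambda=\varepsilon m/(2N_0\Delta r)$. This is the exponential mechanism [MT], and composition gives (a).

For accuracy, translate so that the minimum of $s$ is $s(0)=0$. Convexity gives $s(\theta/2)\le s(\theta)/2$, so $\int e^{-\lambda s/2}\le2^N\int e^{-\lambda s}$. Hence $\Pr[s>t]\le2^Ne^{-\lambda t/2}$. With probability $1-1/n$, every release therefore satisfies
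$$s(\theta)\le\min s+\tilde O(\eta^2).\tag{12}$$

**Stage A: candidate centers.** Let $m=m_0$. We use randomly shifted grids, as in the private clustering algorithm of [BDLMZ].

Shift the cube $[-2n^3,2n^3]^m$ by a uniform vector in $[-n^3,n^3]^m$. Consider its $\Lambda=O(\log n)$ dyadic subdivisions, down to side at most $1/n$. Initially the whole cube is *active*. In each of $m\Lambda$ rounds:

1. Halve every active box along the next coordinate in cyclic order.
2. Let $(Q_j)$ be the current partition of the cube into closed boxes. Release a probability vector $p$ with score $\min\{\mathrm{cost}:J\sim p,\ Y\in Q_J\}$.
3. Declare active exactly the newly created boxes with $p_j\ge1/(4k)$.

At most $4k$ boxes are active in a round, so there are $\tilde O(k)$ boxes in total. Repeat with $C\log k$ independent shifts. The centers of all boxes created form the candidate set $\mathcal N$.

These scores have minimum zero. By (11) and (12), each witness has $\|Y-Y_m^*\|_2=\tilde O(\eta)$. For a block $b$, let $y_b$ be the value of $Y^0_m$ on it, and put
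$$\rho_b^2=\mathbb E\big[\|Y_m^*-y_b\|^2\mid U\in b\big],\qquad\eta_b^2=\sum_{\text{witnesses}}\mathbb E\big[\|Y-Y_m^*\|^2\mid U\in b\big].$$
Their averages over $b$ are $\sigma_m^2$ and $\tilde O(\eta^2)$ respectively.

Let $t_b$ be the smallest grid side that is at least $8\sqrt m\rho_b$, or the side of the whole cube if there is none. Call a vertex of block $b$ *nice* if its point in $Y_m^*$ satisfies two conditions:

- It lies in the same cell of side $t_b$ as $y_b$.
- In each of the $\Lambda$ subdivisions, of side $t$ say, it is farther than $t/(16m\Lambda)$ from the boundary of its cell.

A random grid of side $t$ separates $y$ and $y'$ with probability at most $\|y-y'\|_1/t$. So the first condition fails for an expected fraction of at most $1/8$ of the block. A union bound over coordinates and subdivisions gives the same for the second. Hence at least half of the block is nice with probability at least $1/2$. With probability $0.9$, every block has a shift for which this happens.

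Fix such a shift for $b$. Let $Q$ be the last box created that contains $y_b$, and let $t$ be its shortest side. Its diameter is at most $2\sqrt m\,t$.

Suppose $t>t_b$. Then $Q$ contains all nice points, which have mass at least $1/(2k)$. Also, $Q$ was not made active, so the witness of that round gives its label mass less than $1/(4k)$. That witness therefore moves at least a quarter of the block by at least $t/(16m\Lambda)$. This gives $t\le32m\Lambda\eta_b$.

In all cases, then, $t\le\max(t_b,32m\Lambda\eta_b)$. Averaging over the blocks gives
$$\|\mathrm{dist}(Y_m^0,\mathcal N)\|_2\lesssim m\sigma_m+\tilde O(\eta).$$

**Stage B: weights.** Write $\mathcal N=\{c_j\}$. Release a probability vector $p$ with score
$$\min\{\mathrm{cost}+\|Y-c_J\|_2^2:\ J\sim p\}.$$
The minimum score is at most $\|\mathrm{dist}(Y_m^*,\mathcal N)\|_2^2$. By (11) and (12), the measure $\sum p_j\delta_{c_j}$ is within $O(m\sigma_m)+\tilde O(\eta)$ of the law of $Y_m^0$ in $W_2$.

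Apply a polynomial-time constant-factor $k$-means algorithm [KMN+] to this public measure, and move each atom to its assigned center. Since $Y_m^0$ takes at most $k$ values, the error grows by a constant factor.

Write $w_m$ for the $W_2$ distance from our current $k$-atom measure to the law of $Y^0_m$. We have shown
$$w_{m_0}\lesssim\sigma\log k+\tilde O(\eta).\tag{13}$$

**Stage C: raising the dimension.** Let $\sum p_j\delta_{c_j}$ be the current measure in dimension $m$, and let $m'$ be the next dimension. Let $\pi$ be the rescaled coordinate projection with $\pi Y^*_{m'}=Y^*_m$. It satisfies $\|\pi\|_{op}\le\sqrt g$.

Keep the weights $p$, and release new centers $c'_j\in[-3n^3,3n^3]^{m'}$ with score
$$\min\big\{\mathrm{cost}+g^{-2}\|\pi Y-c_J\|_2^2:\ J\sim p,\ \mathbb E[Y\mid J]=c'_J\big\}.$$
Taking $Y=Y^*_{m'}$ and an optimal coupling shows that the minimum score is at most $g^{-2}(w_m+\sigma_m)^2$.

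For the witness of the released centers, put $e_1=\|Y-Y_{m'}^*\|_2$ and $e_2=\|\pi Y-c_J\|_2$. By (11) and (12),
$$(g^2e_1^2+e_2^2)^{1/2}\le w_m+\sigma_m+\tilde O(\eta).$$

Let $v_m=\|Y_m^0-\mathbb E[Y_m^0\mid J]\|_2$, and define $v_{m'}$ with the same $J$. Their squares are the same nonnegative combination of squared distances between block values, in dimensions $m$ and $m'$ respectively. Hence $v_{m'}\le(1+3\zeta_m)v_m$. Also,
$$v_m\le\|Y_m^0-c_J\|_2\le\sigma_m+\sqrt g\,e_1+e_2,$$
$$w_{m'}\le\|Y_{m'}^0-\mathbb E[Y\mid J]\|_2\le v_{m'}+\sigma_{m'}+e_1.$$
Applying Cauchy–Schwarz to $2\sqrt g\,e_1+e_2$, we obtain
$$w_{m'}\le(1+3\zeta_m)\sqrt{1+4/g}\;w_m+O(\sigma_m+\sigma_{m'})+\tilde O(\eta).$$

We have $\sum\zeta_m=O(1)$, and there are $O(g)$ steps, so the product of the multipliers is $O(1)$. With (13), this gives $w_r\lesssim\sigma\log k+\tilde O(\eta)$. Finally, undo the rotation $O$.

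**Amplification.** The procedure succeeds with probability at least $2/3$. Run it $O(\log n)$ times with the same $\Phi$, counting all releases in $N_0$. Return the output with the smallest median $W_2$ distance to the others. This proves (b). ∎

## 6. Proof of Theorem 1

We may assume that $n$ is large and $n\varepsilon\ge k^2$, since otherwise the bound is trivial. The algorithm is:

1. Form $\Phi$ as in Proposition 7, keeping the frames secret.
2. Apply Proposition 8 with $\Delta=C\log^5n/n$ to obtain $\hat\mu$.
3. Output $\mathcal W(\hat\mu)$, clipped to $[0,1]$.

**Privacy.** For neighboring graphs, couple the potentials as in Proposition 7(a). Proposition 8(a) holds for every realization of the coupling. Averaging over the coupling gives $\varepsilon$-node-privacy.

**Accuracy.** By Propositions 7 and 8 and (10), with probability $1-1/n$,
$$\delta_2(\hat W,B_0)\lesssim\omega\log k+\tilde O\big(k/\sqrt{n\varepsilon}\big).$$
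The error is always at most $1$. Square, take expectations, and use Lemma 4.

**Running time.** Every score is defined by convex programs nested to constant depth. Each has $\mathrm{poly}(n)$ variables and a polynomially bounded objective. By (3), the variable $x$ may be restricted to a ball of polynomial radius. The matrices $T(X,Y)$ and $\psi(X)$ are computed from eigendecompositions.

The ellipsoid method [GLS] therefore evaluates each score within $2^{-b}$ in time $\mathrm{poly}(n,b)$. Log-concave sampling [LV] implements each release within total variation $2^{-b}$ in time $\mathrm{poly}(n,b)$.

The centers used in (7) need only be approximate. Indeed, (9) holds for any two points of $\mathcal C$, so an error of $2^{-b}$ in a center changes $\Phi$ by $2^{-b}\mathrm{poly}(n)$ after coupling the frames.

**Finite precision.** In the ideal algorithm, round to precision $n^{-C}$ the released values, the shifts, the copy of $O$ used to rotate back, and the output. This preserves privacy and accuracy. The output now lies in a fixed set $\Omega$ with $\log|\Omega|\le\mathrm{poly}(n)$.

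With $b=\mathrm{poly}(n)$, the implementation is within total variation $\varepsilon/(2n|\Omega|)$ of the ideal algorithm on every input. In both algorithms, replace the output by a uniform element of $\Omega$ with probability $1/n$. All their output probabilities then agree within a factor $e^{\varepsilon}$. So the implementation is $3\varepsilon$-node-private, and its risk increases by $O(1/n)$. Rescaling $\varepsilon$ finishes the proof. ∎

**Remark (unknown density).** In [BCS, C+] the density is unknown, but the ratio of the largest to the average edge probability has a known bound $R$. Let $\bar d\ge1$ be the expected average degree, and assume $n\varepsilon\ge CR\log^2n$.

For each power of two $D\le40Rn$, let $F_D$ be the largest entry sum of a symmetric matrix between $0$ and $A$ with row sums at most $D$. Then $F_D/(nD)$ has sensitivity $2/n$. The Laplace mechanism releases all these values within $1/(1000R)$, with probability $1-1/n$.

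With probability $1-O(1/\bar d)$, we have $F_D\le2n\bar d$ for all $D$, and $F_D\ge n\bar d/2$ for $D\ge20R\bar d$. The latter uses the degree bound in Lemma 4. So the largest $D$ whose released value exceeds $1/(100R)$ lies in $[20R\bar d,400R\bar d]$, an interval containing at most five powers of two.

Run the algorithm with $d=\min(D,n)$, normalize its output, and clip it to $[0,R]$. This gives Theorem 1 for the normalized graphon, with constants depending on $R$.

## 7. Proof of Theorem 2

One exponential mechanism gets most rows of $B_0$ right. Repairing the remaining rows is a choice among far fewer candidates, so it leaves far fewer wrong rows. We iterate until none remain.

Let $\mathcal B$ be the set of symmetric $k\times k$ matrices with entries in $\{0,\frac1n,\dots,1\}$. Rounding, we may assume $B_0\in\mathcal B$. Put $\gamma^2=C(a^2+\log k/d)$.

**A deletion score.** For $S\subseteq[n]$, let $\mathcal H_S$ consist of the differences $M_{B,z}-M_{B',z'}$, with $B,B'\in\mathcal B$, after zeroing all rows and columns outside some subset of $S$. Say that $B$ *fits on $S$* if, for some equipartition $z$,
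$$|\langle A/d-M_{B,z},H\rangle|\le\gamma\|H\|+\gamma^2\qquad\text{for all }H\in\mathcal H_S.$$

Let $\mathrm{del}(B)$ be the least value of $n-|S|$ over sets $S$ on which $B$ fits. Fitting depends only on the subgraph induced on $S$, and it passes to subsets. So $\mathrm{del}(B)$ changes by at most $1$ between neighbors.

For fixed $H$, the quantity $\langle A-\mathbb EA,H\rangle/d$ is a sum of independent terms bounded by $2/(nd)$, with variance at most $2\|H\|^2/(nd)$. Moreover,
$$\log|\mathcal H_{[n]}|\lesssim n\log k+k^2\log n\lesssim n\log k,\qquad\|\mathbb EA/d-M_0\|\le a+O(n^{-1/2}).$$
By Bernstein's inequality and a union bound, $B_0$ fits on $[n]$ with $z=z_0$, with probability $1-1/n$. We assume this event in the accuracy analysis.

**Distance after discarding blocks.** For real $j\ge0$, let $D_j(B,B')$ be the minimum of
$$\frac1k\Big(\sum_{x,y\in J}\big(B(\pi x,\pi y)-B'(x,y)\big)^2\Big)^{1/2}$$
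over permutations $\pi$ of $[k]$ and sets $J\subseteq[k]$ with $k-|J|\le j$. Then
$$D_{j+j'}(B,B'')\le D_j(B,B')+D_{j'}(B',B''),$$
and $\delta_2\le D_j$ whenever $j<1$.

**Lemma 9.** If $\mathrm{del}(B)\le t$, then $D_{9tk/n}(B,B_0)\le27\gamma$.

*Proof.* Let $S$ and $z$ witness the fit, and let $H$ be $M_{B,z}-M_0$ restricted to $S\times S$. The two fitting inequalities give $\|H\|^2\le2\gamma\|H\|+2\gamma^2$, so $\|H\|\le3\gamma$.

Form the bipartite multigraph with one edge $(z_0(i),z(i))$ for each $i\in[n]$. It is $(n/k)$-regular, so it splits into $n/k$ perfect matchings $\pi_u$. Let $J_u$ be the set of $x\in[k]$ whose edge in $\pi_u$ comes from a vertex of $S$. Put
$$E_{uv}(x,y)=B(\pi_ux,\pi_vy)-B_0(x,y).$$
For independent uniform $u,v$,
$$\mathbb E(k-|J_u|)\le tk/n,\qquad\mathbb E\,k^{-2}\big\|E_{uv}|_{J_u\times J_v}\big\|^2=\|H\|^2.$$

We need the same permutation on rows and columns. For this we adapt an argument of Pikhurko [P]. Draw a third independent index $w$, and write $x'=\pi_w^{-1}\pi_ux$. Then
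$$E_{uu}(x,y)=E_{uv}(x,y)+E_{wu}(x',y)-E_{wv}(x',y).$$
Let $J=J_u\cap J_v\cap\{x:x'\in J_w\}$. It follows that
$$\mathbb E(k-|J|)\le3tk/n,\qquad\mathbb E\,k^{-1}\big\|E_{uu}|_{J\times J}\big\|\le9\gamma.$$
By Markov's inequality, some choice of $u,v,w$ meets both bounds within a factor $3$. ∎

**The estimator.** Start from any fixed $\hat B_0\in\mathcal B$, and put $j_i=k(2k)^{-i/\ell}$.

For $i=0,\dots,\ell-1$, the candidates are the matrices in $\mathcal B$ that agree with $\hat B_i$ outside at most $j_i$ rows and the same columns. Choose $\hat B_{i+1}$ among them with probability proportional to $\exp(-\varepsilon s_i(B)/(2\ell))$, where
$$s_i(B)=\min\big\{\mathrm{del}(B')+jn/k:\ B'\in\mathcal B,\ j\ge0,\ D_j(B,B')\le27i\gamma\big\}.$$
Output $\hat B_\ell$. Each score has sensitivity $1$, so the estimator is $\varepsilon$-node-private.

We prove by induction that $D_{j_i}(\hat B_i,B_0)\le27i\gamma$. For $i=0$ this holds because $j_0=k$.

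Assume it for $i$. Overwrite the discarded rows and columns of $\hat B_i$ with the corresponding entries of $B_0$. The result is a candidate with score $0$.

If $j_i<1$, it is the only candidate. Otherwise there are $\exp(O(j_ik\log n))$ candidates. In both cases, with probability $1-n^{-2}$, the chosen candidate has score
$$t\lesssim\ell j_ik\log n/\varepsilon.$$
Lemma 9 and the triangle inequality give $D_{9tk/n}(\hat B_{i+1},B_0)\le27(i+1)\gamma$. The hypothesis on $n\varepsilon$ gives $9tk/n\le j_{i+1}$, which completes the induction.

Since $j_\ell=1/2$, we conclude that $\delta_2(\hat B_\ell,B_0)\le27\ell\gamma$ with probability $1-O(1/n)$. The error is always at most $1$, so the theorem follows. ∎

## 8. Proof of Theorem 3

**Upper bound.** Take $k=\lfloor c\sqrt{n\varepsilon}/\log n\rfloor$. If $k<2$ or $d<2$, the bound is trivial. Otherwise, discard fewer than $k$ vertices so that $k$ divides $n$.

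Let $z_0$ group the vertices in increasing order of $\xi_i$, and let $B_0(x,y)=W(x/k,y/k)$. Then $\delta_2(B_0,W)\lesssim k^{-\alpha}$. With probability $1-1/n$, every order statistic $\xi_{(i)}$ is within $O(\sqrt{\log n/n})=O(1/k)$ of $i/n$. On this event we may take $a=Ck^{-\alpha}$. Theorem 2 with $\ell=\lceil\log_2k\rceil$ gives risk $\tilde O(1/d+(n\varepsilon)^{-\alpha})$.

**Lower bound $(n\varepsilon)^{-\alpha}$.** For all large $k$, there are $e^{ck^2}$ symmetric $0/1$ matrices of size $k\times k$ with pairwise $\delta_2$ distance at least an absolute constant $c_0>0$ [MS].

Fix a small constant $\zeta>0$. Put $\varphi(x)=\min\{1,\mathrm{dist}(kx,\mathbb Z)/\zeta\}$, and for each matrix $B$ in the packing let
$$W_B(x,y)=\zeta k^{-\alpha}\varphi(x)\varphi(y)\,B(\lceil kx\rceil,\lceil ky\rceil).$$
Then $|W_B(p)-W_B(p')|\le k^{-\alpha}\min\{1,k\|p-p'\|_1\}$, so $W_B$ is in the Hölder class. Since $\varphi(x)\varphi(y)=1$ outside a set of measure $4\zeta$, these graphons are separated by at least $\zeta k^{-\alpha}(c_0-4\sqrt\zeta)\gtrsim k^{-\alpha}$.

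Suppose that for every $B$ an estimator comes within a third of this separation with probability at least $1/2$. Any two graphs are joined by at most $n$ neighbor steps. So on a fixed graph, the estimator lands in each of $e^{ck^2}$ disjoint balls with probability at least $e^{-n\varepsilon}/2$. This is impossible for $k=\lceil C\sqrt{n\varepsilon}\rceil$. Hence the risk is $\gtrsim(n\varepsilon)^{-\alpha}$.

**Lower bound $1/d$.** This is the standard second-moment argument and does not use privacy. Compare $W_0=\frac12$ with $W_1=\frac12+\theta(x-\frac12)(y-\frac12)$. Their distance is $\theta/12$.

For two independent label sequences $\xi,\xi'$, put $s_i=(\xi_i-\frac12)(\xi'_i-\frac12)$. The $\chi^2$ divergence between the two graph laws satisfies
$$1+\chi^2=\mathbb E\prod_{i<j}(1+\lambda s_is_j)\le\mathbb E\exp\Big(\frac\lambda2\Big(\sum_is_i\Big)^2\Big)$$
for some $0\le\lambda\le4d\theta^2/n$. The $s_i$ are independent, bounded and centered. For $\theta=c/\sqrt d$ with $c$ small, the right side is therefore at most $1.1$. Le Cam's two-point method gives risk $\gtrsim1/d$. ∎
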